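\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}
\def\tb{\qopname\relax o{tb}}
\newcommand{\IIr}{\overrightarrow{\mathrm{II}}}
\newcommand{\IIl}{\overleftarrow{\mathrm{II}}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title[Infinitely many non-destabilizable knots of one type]{Distinguishing infinitely many non-destabilizable Legendrian and transverse knots of one topological type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
I.\,Dynnikov and V.\,Shastin showed how to distinguish Legendrian knots by comparing rectangular diagrams up to exchange moves. We single out a class of diagrams for which the method also distinguishes transverse knots without any search, and we construct infinite families of such diagrams within one knot type. This disproves the conjecture that every knot type has only finitely many non-destabilizable Legendrian representatives or, equivalently, only finitely many non-simplifiable rectangular diagrams. The conjecture fails even for hyperbolic knots, and so does its transverse version. Moreover, in a single hyperbolic knot type, the number of non-destabilizable knots sharing their classical invariants can grow faster than any prescribed power of the Thurston--Bennequin number.
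\end{abstract}
\maketitle

\section*{Introduction}

Every Legendrian knot in $\mathbb S^3$ is obtained by stabilizations from a non-destabilizable one. So the classification of Legendrian knots of a given topological type begins with listing the non-destabilizable ones. The list is known, and finite, for the unknot (Eliashberg--Fraser~\cite{EF}), for torus knots and the figure eight knot (Etnyre--Honda~\cite{EH}), and for twist knots (Etnyre--Ng--V\'ertesi~\cite{ENV}).

A rectangular diagram determines two Legendrian knots, one for the standard contact structure and one for its mirror image. I.\,Dynnikov and V.\,Shastin~\cite{DS} proved that this pair determines the diagram up to exchange moves if the orientation-preserving symmetry group of the knot is trivial. They deduced an algorithm for comparing such Legendrian knots, and they distinguished two Legendrian knots given by diagrams that admit no non-trivial exchange move. I.\,Dynnikov~\cite{TL} extended the method to transverse knots, and I.\,Dynnikov and M.\,Prasolov~\cite{DP} removed the assumption on symmetries.

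Thus any two Legendrian knots can now be compared. Passing from comparison to classification runs into a folklore conjecture, recorded as~\cite[Conjecture~1.1]{DP}: \emph{each link type has only finitely many non-destabilizable Legendrian representatives.} By~\cite{bypasses} it is equivalent to~\cite[Conjecture~1.3]{DP}: \emph{each link type has only finitely many rectangular diagrams that cannot be simplified by exchange moves and destabilizations.} The latter would extend the monotonic simplification approach of~\cite{Dyn} from the unknot to all links.

Colin, Giroux, and Honda~\cite{CGH} proved finiteness when the Thurston--Bennequin number is fixed, and Etnyre~\cite{Et} proved the analogous statement for transverse knots. Non-destabilizable knots arbitrarily far from the maximal Thurston--Bennequin number were found by Etnyre, LaFountain, and Tosun~\cite{ELT}. Hsueh and Kegel~\cite{HK} deduced that non-simplifiable diagrams can be arbitrarily far from minimal. In these examples the knot type changes as the gap grows.

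In this paper we show that both conjectures are false. The simplest counterexample given here is a sequence of diagrams of one knot that have $19, 23, 27,\ldots$ vertical edges and admit neither a non-trivial exchange move nor a destabilization. The main result, Theorem~\ref{main}, goes further in three ways. The knot type is hyperbolic. The number of representatives with equal classical invariants has polynomial growth of degree at least~$d$, for any prescribed~$d$. Finally, even the transverse push-offs are non-destabilizable and pairwise distinct. No computer is used.

Our diagrams contain a long spiral, which can be unwound by a Legendrian isotopy for one of the two contact structures but not for the other. The construction was suggested by the role of twisting along tori in~\cite{CGH}. To handle transverse knots we draw a diagram as a monotone curve on the torus, an idea taken from~\cite{TL}.

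The plan is as follows. In Section~\ref{leg-sec} we state the main theorem. In Section~\ref{rd-sec} we recall the facts about rectangular diagrams that we need and state a rigidity theorem, which is proved in Section~\ref{rigid-sec}. The diagrams are constructed in Section~\ref{spiral-sec}. Section~\ref{app-sec} contains the proof of the main theorem, except for hyperbolicity, which is established in Section~\ref{hyp-sec}.

\section{Legendrian and transverse knots}\label{leg-sec}

We use the conventions of~\cite{DS}. All knots are oriented. The standard contact structure is denoted by $\xi_+$ and its mirror image by~$\xi_-$. Unless stated otherwise, Legendrian and transverse knots are taken with respect to~$\xi_+$. The stabilizations $S_\pm$ change the pair $(\tb,r)$, formed by the Thurston--Bennequin and rotation numbers, by $(-1,\pm1)$.

For a Legendrian type $\mathscr L$, let $\mathscr T(\mathscr L)$ be the type of its transverse push-off, whose self-linking number is $\tb-r$. Every transverse type arises in this way. By~\cite{EFM},
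\begin{equation}\label{efm}
\mathscr T(\mathscr L)=\mathscr T(\mathscr L')\quad\Longleftrightarrow\quad S_-^i(\mathscr L)=S_-^j(\mathscr L')\text{ for some }i,j\geqslant0.
\end{equation}
The stabilization of $\mathscr T(\mathscr L)$ is $\mathscr T(S_+(\mathscr L))$. A Legendrian or transverse type is \emph{non-destabilizable} if it is not a stabilization of another one.

\begin{theo}\label{main}
For every $d\geqslant0$ there are a hyperbolic knot type~$\mathscr K$, integers $t,r_0$, and positive integers $n,N$ with the following property. For every $k\geqslant0$, the type $\mathscr K$ contains at least
$$\frac1N\binom{k+d}{d}$$
non-destabilizable Legendrian types with $(\tb,r)=(t-2nk,\,r_0)$ whose transverse push-offs are non-destabilizable and pairwise distinct.
\end{theo}

The proof is given in Section~\ref{app-sec}.

\section{Rectangular diagrams of knots}\label{rd-sec}

Let $\mathbb T^2$ be the torus with coordinates $\theta$, increasing to the right, and $\varphi$, increasing upward. A \emph{rectangular diagram} $R$ is a finite set of \emph{vertices} in $\mathbb T^2$, marked with signs, such that each occupied row or column contains exactly one vertex of each sign. These two vertices form an \emph{edge}. Horizontal edges are directed from $-$ to $+$, and vertical ones from $+$ to~$-$. The number of vertical edges is denoted by~$c(R)$.

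The \emph{planar diagram} of $R$ is obtained by cutting the torus into a square and drawing the edges as segments, with the vertical ones overpassing. Turned by $\pi/4$ counterclockwise, it gives the front of a $\xi_+$-Legendrian type $\mathscr L_+(R)$. Turned clockwise, it gives the front of a $\xi_-$-Legendrian type $\mathscr L_-(R)$. We have (see~\cite{bypasses})
\begin{equation}\label{tb-sum}
\tb(\mathscr L_+(R))+\tb(\mathscr L_-(R))=-c(R).
\end{equation}
We write $\mathscr T(R)$ for $\mathscr T(\mathscr L_+(R))$.

Up to combinatorial equivalence, an \emph{exchange move} is a sequence of swaps of two neighboring parallel edges whose endpoints project to four distinct non-alternating points of the circle. Diagrams related by exchange moves form an \emph{exchange class}.

A \emph{stabilization} replaces a vertex by the other three corners of a rectangle containing no further vertices. It is of \emph{type} II if the replaced vertex is the upper left or the lower right corner. In this case it is of type $\IIr$ if the two new edges, drawn as sides of the rectangle, point right and up. It is of type $\IIl$ if they point left and down. A \emph{destabilization} is the inverse operation. Up to exchange moves, any stabilization or destabilization is \emph{local}, meaning that no occupied row or column passes between the sides of the rectangle.

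We use three known results.

\begin{theo}[\cite{OST}; see {\cite[Theorem~4.1]{DS}}]\label{ost}
Exchange moves preserve $\mathscr L_+$ and $\mathscr L_-$. Stabilizations of types $\IIr$ and $\IIl$ preserve $\mathscr L_-$ and act on $\mathscr L_+$ as $S_-$ and $S_+$, respectively.
\end{theo}

\begin{theo}[{\cite[Corollary~1]{bypasses}}; see also {\cite[Theorem~1.2]{DP}}]\label{bypass}
If $\mathscr L_+(R)=S_+(\mathscr L)$ \textup(respectively, $\mathscr L_+(R)=S_-(\mathscr L)$\textup) for some $\mathscr L$, then, after a sequence of exchange moves, $R$ admits a destabilization of type $\IIl$ \textup(respectively,~$\IIr$\textup).
\end{theo}

The \emph{symmetry group} of a knot $K$ is the group of isotopy classes of diffeomorphisms of $(\mathbb S^3,K)$ that preserve the orientations of $\mathbb S^3$ and~$K$. It is finite if $K$ is hyperbolic.

\begin{theo}[{\cite[Theorem~4.2]{DS}} for $N=1$; {\cite[Corollary~4.9]{DP}}]\label{count}
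If the symmetry group of a knot has finite order~$N$, then at most $N$ exchange classes of its diagrams have a given pair $(\mathscr L_+,\mathscr L_-)$.
\end{theo}

Now we draw diagrams differently. Draw every horizontal edge as the arc in $\mathbb T^2$ running from its initial vertex \emph{to the right}, and every vertical edge as the arc running from its initial vertex \emph{upward}. This gives a closed oriented curve $\Gamma(R)$, and the arcs are called its edges. Its \emph{crossings} are the points where a horizontal and a vertical edge meet transversally in their interiors.

A \emph{triangle} of $\Gamma(R)$ is a rectangle whose sides lie in $\Gamma(R)$, whose interior is disjoint from $\Gamma(R)$, and whose corners are three crossings and one vertex of~$R$.

\begin{defi}
A diagram $R$ is \emph{rigid} if the endpoints of any two neighboring parallel edges project to four distinct alternating points of the circle. It is \emph{stably rigid} if, in addition, every edge of $\Gamma(R)$ contains a crossing and $\Gamma(R)$ has no triangles.
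\end{defi}

Exchange moves do not change the combinatorial type of a rigid diagram. Nor does a rigid diagram admit a destabilization, since a local destabilization requires two neighboring columns with vertices in a common row. The next theorem says that much of this survives stabilizations of type~$\IIr$. Isotopies of curves are ambient and respect orientations.

\begin{theo}\label{key}
Let $R$ be a stably rigid diagram of a knot, and let $R'$ be obtained from $R$ by exchange moves and stabilizations of type $\IIr$. Then $\Gamma(R')$ is isotopic to $\Gamma(R)$ in $\mathbb T^2$, and $R'$ admits no destabilization of type~$\IIl$.
\end{theo}

\section{Stably rigid diagrams}\label{rigid-sec}

Fix a stably rigid diagram $R$. Call a passage of a curve through a crossing \emph{flat} if it goes along the horizontal edge, and \emph{steep} otherwise. The flat and the steep directions form a positive basis, so isotopies preserve the kind of each passage.

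Every edge of $\Gamma(R)$ contains a crossing. Hence the arc of $\Gamma(R)$ between two successive passages contains no vertex if they are of the same kind, and exactly one vertex otherwise. This has two consequences for any diagram $R'$ such that $\Gamma(R')$ is isotopic to $\Gamma(R)$:
\begin{itemize}
\item the passages on one edge of $\Gamma(R')$ correspond to passages on one edge of~$\Gamma(R)$;
\item $\Gamma(R')$ has no triangles.
\end{itemize}

The reflection $(\theta,\varphi)\mapsto(\varphi,\theta)$, combined with reversing all signs, preserves stable rigidity and interchanges horizontal and vertical edges. We use it to omit symmetric cases.

\begin{lemm}\label{cover}
Suppose $\Gamma(R')$ is isotopic to $\Gamma(R)$. Let $e_1'$, $e_2'$ be neighboring horizontal edges of $\Gamma(R')$ with endpoints in four distinct columns. Then their projections do not cover the whole $\theta$-circle.
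\end{lemm}

\begin{proof}
Suppose they do, and let $e_2'$ be the upper edge. We work in the universal cover $\mathbb R^2$, with periods $(1,0)$ and $(0,1)$. The components of the complement of a lifted curve are called \emph{faces}. Choose the lifts so that $e_2'$ begins above an interior point of $e_1'$ and ends above an interior point of $e_1'+(1,0)$.

The edge preceding $e_2'$ crosses $e_1'$, and the edge following $e_1'$ crosses $e_2'$. These four edges bound a rectangle $\beta'$. No vertical edge passes through $\beta'$, since the leftmost one would cut off a triangle. So $\beta'$ is a face.

Join $e_1'+(1,0)$ to $e_2'$ by a vertical segment $\sigma$ avoiding the occupied columns, and let $F'$ be the face containing its interior. Let $a'$ be the last crossing before the lower end of $\sigma$, and let $b'$ be the first crossing after its upper end. Then
\begin{equation}\label{ab}
\theta(a')<\theta(b').
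\end{equation}

Let $\beta,F,a,b$ be the images of $\beta',F',a',b'$ under the isotopy to $\Gamma(R)$. Let $e_i$ be the edge of $\Gamma(R)$ that receives the passages on $e_i'$. Then $\beta$ is a rectangle whose lower right corner is the end of $e_1$ and whose upper left corner is the beginning of~$e_2$.

The upper end of $\sigma$ is preceded by a crossing on $e_2'$, and the lower end is followed by a crossing on $e_1'+(1,0)$. Therefore $F$ adjoins $e_2$ from below at a point $z_2$, and adjoins $e_1+(1,0)$ from above at a point $z_1$. We can choose these points so that $b$ is the first crossing after $z_2$ and $a$ is the last crossing before~$z_1$.

We need the following property of faces.

\smallskip
$(*)$ \emph{If one point of $F$ lies above and to the left of another, then the rectangle having them as opposite corners lies in~$F$.}
\smallskip

Indeed, every lift of $\Gamma(R)$ is an infinite staircase, and a staircase meeting this rectangle would separate the two points. When applying $(*)$ to $z_1$ or $z_2$, we push them slightly into~$F$.

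\smallskip\noindent\emph{Step 1: $e_1$ and $e_2$ are neighbors.}
Suppose not, and let $\rho_1,\ldots,\rho_l$ be the horizontal edges at the levels between them, listed upward. They miss the translates of $\beta$, so we may lift them to the vertical strip between $\beta$ and $\beta+(1,0)$. By rigidity, the projections of $\rho_i$ and $\rho_{i+1}$ overlap. Rigidity also shows that $\rho_1$ passes over the beginning of $e_1+(1,0)$, since it does not pass over the end. Likewise $\rho_l$ passes under the end of~$e_2$.

Pick a point $u_i\in F$ at the level of $\rho_i$ for each~$i$. We claim that $\rho_i$ lies to the left of~$u_i$. If this failed for $i=1$, the rectangle with corners $u_1$ and $z_1$ would contain the left end of $\rho_1$, contrary to~$(*)$. If it held for $i$ and failed for $i+1$, then $u_{i+1}$ would lie to the left of $u_i$, and the rectangle with these corners would meet $\rho_i$. This proves the claim. But now the rectangle with corners $z_2$ and $u_l$ contains the right end of $\rho_l$, again contrary to~$(*)$.

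\smallskip\noindent\emph{Step 2: there is a directed path from $b$ to $a+(0,1)$.}
By Step~1 and rigidity, the endpoints of $e_1$ and $e_2$ alternate. These edges overlap along $\beta$, so $e_2$ ends to the left of the beginning of $e_1+(1,0)$. Let $v_0,\ldots,v_l$, $l\geqslant1$, be the vertical edges in all the columns from the end of $e_2$ to the beginning of $e_1+(1,0)$, inclusive.

By $(*)$, applied to $z_2$ and $z_1$, none of the $v_i$ passes between the levels of $e_1$ and~$e_2$. So we may lift all of them to the horizontal strip between $e_2$ and $e_1+(1,1)$. Then $v_0$ begins at the end of $e_2$, and $v_l$ ends at the beginning of $e_1+(1,1)$. By rigidity, the top of $v_i$ is higher than the bottom of~$v_{i+1}$.

Start at $z_2$ and walk along the lifted curve. Whenever you meet some $v_i$, follow it to its top and continue along the next horizontal edge. By induction, you leave the column of $v_i$ at least as high as the top of $v_i$. So you either meet $v_{i+1}$ at a crossing or pass above it. You cannot pass above $v_l$, so you meet it at a crossing and then arrive at $z_1+(0,1)$. The first crossing on this walk is $b$ and the last one is $a+(0,1)$; they may coincide.

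\smallskip
The isotopy carries this walk to a path from $b'$ to $a'+(0,1)$ that follows the orientation of the lifted curve $\Gamma(R')$. The coordinate $\theta$ does not decrease along such a path, which contradicts~\eqref{ab}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
A local stabilization of type $\IIr$ adds a small step to the curve, which is an isotopy. So for the first assertion it suffices to consider a swap of two neighboring horizontal edges in a diagram $R'$ whose curve is isotopic to $\Gamma(R)$.

By Lemma~\ref{cover}, the projections of the two edges are disjoint or nested. If they are disjoint, the swap is an isotopy. Suppose they are nested. One of the two vertical edges adjacent to the shorter edge crosses the longer one. If the shorter edge had crossings, then the crossing nearest to that vertical edge would be a corner of a triangle. So it has none. The swap then just slides one crossing along the longer edge, which is again an isotopy.

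Now suppose that $R'$ admits a destabilization of type $\IIl$. By the first assertion we may assume that it is local. Up to the reflection, $\Gamma(R')$ then has four successive edges $u',e',v',h'$ placed as follows with respect to the small rectangle of the move:
\begin{itemize}
\item the vertical edge $u'$ ends at the upper right corner;
\item $e'$ runs from there around the torus to the upper left corner;
\item $v'$ runs from there around the torus to the lower left corner;
\item $h'$ starts there and crosses $u'$ at the lower right corner.
\end{itemize}

Let $(p,q)$ be the homology class of the curve. Exactly $q-1$ vertical edges pass through the level of any horizontal edge, and $e'$ crosses all those at its level. Similarly, $v'$ has $p-1$ crossings. Both numbers are positive, because the edges of $\Gamma(R)$ contain crossings. Hence $\Gamma(R)$ has four successive edges $u,e,v,h$ such that $e$ crosses every vertical edge passing through its level, and the first crossing on $h$ is with~$u$.

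Let $w$ be the right neighbor of $v$. By rigidity, $w\ne u$, and $w$ passes through the level of $e$ or through that of~$h$. In the first case $e$, which ends at $v$, misses~$w$. In the second case the first crossing on $h$ is with~$w$. Both cases are impossible.
\end{proof}

\begin{coro}\label{trans}
\textup{(i)} If $R$ is a stably rigid diagram of a knot, then $\mathscr L_+(R)$ and $\mathscr T(R)$ are non-destabilizable.

\textup{(ii)} Suppose the symmetry group of a knot has finite order $N$. Among any $N+1$ of its stably rigid diagrams having the same $\mathscr L_-$ and the same $\mathscr T$, there are two whose curves $\Gamma$ are isotopic.
\end{coro}

\begin{proof}
(i) For $\mathscr L_+(R)$ this follows from rigidity and Theorem~\ref{bypass}. If $\mathscr T(R)$ is a stabilization, then by~\eqref{efm} we have $S_-^i(\mathscr L_+(R))=S_+(\mathscr L)$ for some $i$ and~$\mathscr L$. Apply $i$ stabilizations of type $\IIr$ to $R$. By Theorems~\ref{ost} and~\ref{bypass}, after some exchange moves the result admits a destabilization of type $\IIl$. This contradicts Theorem~\ref{key}.

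(ii) By~\eqref{efm} and Theorem~\ref{ost}, we can make all the types $\mathscr L_+$ equal by stabilizations of type $\IIr$, without changing $\mathscr L_-$. By Theorem~\ref{count}, two of the resulting diagrams lie in the same exchange class. Now apply Theorem~\ref{key}.
\end{proof}

\section{Spiral diagrams}\label{spiral-sec}

We write diagrams as matrices of signs, with rows numbered from the top. Put
$$X=\begin{pmatrix}\cdot&\cdot&-&\cdot&\cdot\\-&\cdot&\cdot&+&\cdot\\\cdot&+&\cdot&\cdot&-\\\cdot&\cdot&+&\cdot&\cdot\end{pmatrix},\qquad
Y=\begin{pmatrix}\cdot&+&\cdot&\cdot\\\cdot&\cdot&-&\cdot\\-&\cdot&\cdot&+\\\cdot&-&\cdot&\cdot\\\cdot&\cdot&+&\cdot\end{pmatrix},$$
$$W=\begin{pmatrix}\cdot&\cdot&-&\cdot\\\cdot&-&\cdot&+\\-&\cdot&+&\cdot\\\cdot&+&\cdot&\cdot\end{pmatrix},\qquad
J=\begin{pmatrix}-&\cdot\\\cdot&+\end{pmatrix}.$$
For a tuple $\mathbf k=(k_0,\ldots,k_d)$ of non-negative integers with sum $|\mathbf k|$, form the block diagonal matrix
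$$P(\mathbf k)=X\oplus(+)\oplus J^{\oplus k_0}\oplus W\oplus J^{\oplus k_1}\oplus\ldots\oplus W\oplus J^{\oplus k_d}\oplus(-)\oplus Y.$$
Its blocks are called \emph{summands}. A row or column of $P(\mathbf k)$ is \emph{inner} if it contains two vertices, and \emph{outer} if it contains one.

There are $m=2|\mathbf k|+2d+8$ outer rows and $m$ outer columns. Reading the signs in the outer rows, or in the outer columns, gives the same sequence
$$(s_1,\ldots,s_m)=(-,+,\ +,-,\ +,-,\ \ldots,\ +,-,\ -,+).$$
Let $D=\mathrm{diag}(s_1,\ldots,s_m)$. Let $D'$ be obtained from $D$ by inserting empty rows at the positions of the inner rows of $P(\mathbf k)$. Define $D''$ in the same way for columns. For $n\geqslant2$, we define a rectangular diagram with $n$ block rows and $n$ block columns:
$$R_n(\mathbf k)=\begin{pmatrix}P(\mathbf k)&-D'&&&\\&D&-D&&\\&&\ddots&\ddots&\\&&&D&-D\\-D''&&&&D\end{pmatrix}.$$
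It satisfies
\begin{equation}\label{size}
c(R_n(\mathbf k))=nm+2d+3.
\end{equation}

For example, take $n=2$, $d=0$, $k_0=0$. Listing for each row the columns of its negative and its positive vertex, we get
\begin{multline*}
(3,12),(1,4),(5,2),(13,3),(14,6),(7,15),(16,9),(10,17),(8,11),(9,18),\\
(19,10),(12,1),(2,13),(4,14),(15,5),(6,16),(17,7),(18,8),(11,19).
\end{multline*}

\begin{prop}\label{same-type}
Each $R_n(\mathbf k)$ is a diagram of a knot, and $\mathscr L_-(R_n(\mathbf k))$ depends only on $n$ and~$d$.
\end{prop}

\begin{proof}
Consider the part of the planar diagram inside the block $P(\mathbf k)$. The outer rows leave it to the right and the outer columns leave it downward. After the clockwise turn it becomes the front of a Legendrian tangle, in which the outer columns are the left ends and the outer rows are the right ends. The summands are stacked vertically and do not cross each other. We denote these tangles by the same letters.

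The summands $(\pm)$ and $J$ consist of trivial strands. The two arcs of $W$ join its left ends to its right ends. In $X$, two arcs join the left ends $1,3$ and $2,4$ and bound a half-twisted \emph{band}. The third arc, the \emph{hook}, joins the two right ends and passes first over and then under the band. The tangle $Y$ has the same structure, with left and right interchanged.

Close up $P(\mathbf k)$ in the annulus $\mathbb S^1\times\mathbb R$ by joining its $j$th right end to its $j$th left end for all~$j$. This gives the front of a Legendrian link $Q(\mathbf k)$ in the solid torus $J^1(\mathbb S^1)$. One end of the band of $X$ is joined to the hook of $X$, so the three arcs of $X$ become a single arc. Its two ends wind around the annulus, pass through the intermediate summands, and are joined in the same way by~$Y$. Hence $Q(\mathbf k)$ is a knot.

Let $C_n$ be the diagram obtained from $R_n(\mathbf k)$ by replacing each non-empty block with one vertex. Its $\xi_-$-front has no crossings and $2n-2$ cusps, so $\mathscr L_-(C_n)$ is an unknot with $\tb=1-n$. The blocks other than $P(\mathbf k)$ give $m$ vertically shifted copies of this front, and the tangle $P(\mathbf k)$ is inserted at a smooth corner. This means that $\mathscr L_-(R_n(\mathbf k))$ is the Legendrian satellite of $\mathscr L_-(C_n)$ with pattern $Q(\mathbf k)$. A Legendrian satellite depends only on the Legendrian isotopy classes of the companion and the pattern~\cite{NT}.

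It remains to show that the class of $Q(\mathbf k)$ does not depend on $\mathbf k$. Write $I_j$ for $j$ trivial strands, and let $P(\mathbf k)=Z\oplus I_2\oplus Z'$, where $Z$ contains $X$ and $Z'$ contains~$Y$. For some $a$ and $b$, the tangle $Z$ has $a+2$ left and $a$ right ends, and $Z'$ has $b$ left and $b+2$ right ends. Composing tangles from left to right, we have
\begin{equation}\label{unwind}
\begin{aligned}
Z\oplus I_2\oplus Z'&=(Z\oplus I_{b+2})\cdot(I_{a+2}\oplus Z'),\\
Z\oplus Z'&=(I_{a+2}\oplus Z')\cdot(Z\oplus I_{b+2}).
\end{aligned}
\end{equation}
The closures of these two products are isotopic. So any summand $J$ can be deleted.
\end{proof}

We denote the topological type of $R_n(\mathbf k)$ by $\mathscr K_{d,n}$.

\begin{prop}\label{stably}
Each $R_n(\mathbf k)$ is stably rigid.
\end{prop}

\begin{proof}
Reflection in the antidiagonal of the matrix, combined with reversing all signs, interchanges $X$ and $Y$ and preserves $W$ and $J$. It therefore takes $R_n(k_0,\ldots,k_d)$ to $R_n(k_d,\ldots,k_0)$, up to a cyclic shift. So it suffices to consider horizontal edges and positive vertices. We regard the rows and columns that do not meet $P(\mathbf k)$ as outer. Every outer row has one vertex in a diagonal block and one in an off-diagonal block.

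\smallskip\noindent\emph{Rigidity.}
The first and the last row of each summand are outer. So if one of two neighboring rows is inner, both belong to the same summand, and the alternation is read off from $X$, $Y$, or~$W$. Suppose both rows are outer. On passing from the upper row to the lower one, each of the two vertices moves strictly to the right and does not reach the former position of the other. So the endpoints alternate.

\smallskip\noindent\emph{Crossings.}
Let $e$ be the edge of $\Gamma(R_n(\mathbf k))$ in the $j$th outer row of some block row.

If $s_j=-$, then $e$ runs from the diagonal block to the off-diagonal one. Take any $l$ with $s_l=+$. If $l<j$, then $e$ crosses the edge in the $l$th outer column of the off-diagonal block. If $l>j+3$, then $e$ crosses the edge in the $l$th outer column of the diagonal block.

If $s_j=+$, then $e$ runs the other way around the torus. For $s_l=-$, it crosses the edge in the $l$th outer column of the off-diagonal block if $l>j$, and that of the diagonal block if $l<j-1$.

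Half of the signs $s_l$ are positive. Hence
\begin{equation}\label{many}
\text{every outer edge contains at least $m/2-3\geqslant1$ crossings.}
\end{equation}
The inner edges are checked on the matrices. The inner column of $X$, the inner row of $Y$, and the four inner edges of $W$ contain exactly one crossing each. The inner rows of $X$ and the inner columns of $Y$ contain at least two.

\smallskip\noindent\emph{Triangles.}
Suppose that a positive vertex $x$ is a corner of a triangle. The curve turns at $x$ from right to up, so $x$ is the lower right corner. The top side lies on an edge crossing the column of $x$, and the left side lies on an edge crossing the row of~$x$. The triangle contains no other vertex. In particular, the cell diagonally adjacent to $x$ on the upper left is empty. Exactly three positive vertices have this property.

\begin{enumerate}
\item The summand $(+)$. The row above it is the last row of $X$, whose edge ends at the entry $(4,3)$ of $X$ and does not cross the column of~$x$. So the triangle would contain the entry $(3,5)$ of~$X$.
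\item The entry $(1,2)$ of $Y$. The edge in the first column of $Y$ comes from below and ends at the entry $(3,1)$, so it does not cross the row of~$x$. The triangle would contain the summand~$(-)$.
\item The vertex of $-D'$ in the fourth row of $Y$. The edge in the third row of $Y$ stays inside $Y$. So the triangle would contain the preceding vertex of~$-D'$.
\end{enumerate}
Thus there are no triangles.
\end{proof}

\begin{lemm}\label{recover}
For fixed $n$ and $d$, the isotopy class of $\Gamma(R_n(\mathbf k))$ and the number $|\mathbf k|$ determine~$\mathbf k$.
\end{lemm}

\begin{proof}
We may assume that $|\mathbf k|\geqslant1$, so that $m\geqslant10$. An isotopy preserves the cyclic sequence of flat and steep passages. It therefore preserves the cyclic sequence of edges, together with their directions and numbers of crossings.

Mark the edges with exactly one crossing. By~\eqref{many}, these are the inner column of $X$, the inner row of $Y$, and the inner edges of the copies of $W$. The last ones occur along the curve in adjacent pairs, so the inner column of $X$ is the only isolated marked vertical edge. Starting from it, the curve visits the copies of $W$ in order and then reaches~$Y$. Each summand $J$ on the way adds one turn of $2n$ edges. So the numbers of edges between successive visits are $2nk_i$ plus constants independent of $\mathbf k$, for $i=0,\ldots,d$.
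\end{proof}

\section{Applications}\label{app-sec}

\begin{theo}\label{counter}
For all $d\geqslant0$ and $n\geqslant2$, the knot type $\mathscr K_{d,n}$ has infinitely many non-simplifiable rectangular diagrams, infinitely many non-destabilizable Legendrian types, and infinitely many non-destabilizable transverse types. In particular, Conjectures~\textup{1.1} and~\textup{1.3} of~\cite{DP} are false.
\end{theo}

\begin{proof}
By Propositions~\ref{same-type} and~\ref{stably}, the diagrams $R_n(\mathbf k)$ are stably rigid and represent $\mathscr K_{d,n}$. By Corollary~\ref{trans}(i), the types $\mathscr L_+(R_n(\mathbf k))$ and $\mathscr T(R_n(\mathbf k))$ are non-destabilizable.

Since $\mathscr L_-(R_n(\mathbf k))$ is constant, \eqref{tb-sum} and~\eqref{size} give
\begin{equation}\label{tb}
\tb(\mathscr L_+(R_n(\mathbf k)))=t-2n|\mathbf k|,
\end{equation}
where $t$ does not depend on $\mathbf k$. Adding a summand $J$ adds to each non-empty block two corners of the planar diagram that have the same shape and opposite orientations. So the rotation number $r_0$ of $\mathscr L_+(R_n(\mathbf k))$ does not depend on $\mathbf k$. Thus both $\tb$ and the self-linking number tend to $-\infty$ as $|\mathbf k|$ grows.
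\end{proof}

The next statement is proved in Section~\ref{hyp-sec}.

\begin{prop}\label{hyp}
For each $d$, the knot type $\mathscr K_{d,n}$ is hyperbolic for all sufficiently large~$n$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $n$ so that $\mathscr K=\mathscr K_{d,n}$ is hyperbolic, and let $N$ be the order of its symmetry group. There are $\binom{k+d}d$ tuples $\mathbf k$ with $|\mathbf k|=k$. By the preceding proof, the corresponding types $\mathscr L_+(R_n(\mathbf k))$ have $(\tb,r)=(t-2nk,r_0)$. They and their push-offs are non-destabilizable.

The diagrams $R_n(\mathbf k)$ share the type $\mathscr L_-$, and by Lemma~\ref{recover} their curves are pairwise non-isotopic. By Corollary~\ref{trans}(ii), at most $N$ of them have the same transverse type.
\end{proof}

\begin{rema}
We do not know which knot types have only finitely many non-destabilizable Legendrian representatives. Nor do we know whether the growth in Theorem~\ref{main} can be faster than polynomial within one knot type.
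\end{rema}

\section{Appendix: hyperbolicity}\label{hyp-sec}

Here we prove Proposition~\ref{hyp} by cut-and-paste arguments of the kind used by Lickorish~\cite{Li} and Soma~\cite{So}.

Draw $Q=Q(0,\ldots,0)$ in a round planar annulus. Let $O$ be the axis of the annulus, completed by the point at infinity, and put $\Lambda=Q\cup O$. By the proof of Proposition~\ref{same-type}, the knot $\mathscr K_{d,n}$ is obtained from $Q$ by $n-1$ full twists along a disc spanning~$O$. So its exterior is a Dehn filling of the exterior of $\Lambda$, with different slopes for different~$n$. By Thurston's hyperbolic Dehn filling theorem~\cite{Th}, it suffices to show that $\Lambda$ is hyperbolic.

Take disjoint closed curves $\gamma_0,\ldots,\gamma_d$ parallel to the core of the annulus. The curve $\gamma_0$ passes through the stack of summands just below $X$, and $\gamma_i$ passes just below the $i$th copy of~$W$. The summands above each curve have two more left ends than right ends, so we may assume that each $\gamma_i$ crosses $Q$ exactly twice.

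Cap $\gamma_i$ off above and below the plane to get disjoint spheres $\Sigma_i$, each meeting $Q$ twice and $O$ twice. They cut $\mathbb S^3$ into a ball $\Omega_0$ containing $X$, spherical shells $\Omega_1,\ldots,\Omega_d$ each containing one copy of $W$, and a ball $\Omega_{d+1}$ containing~$Y$.

The tangles $X$, $Y$, $W$ are \emph{trivial}: their arcs can be moved simultaneously into the boundary of the ball. Indeed, $X$ and $Y$ are clasps with one arc doubled. The tangle $W$ becomes a twist with two crossings once the crossing between its last row and its last column is undone. So the complements of these tangles have free fundamental groups and contain no incompressible tori.

\begin{lemm}\label{annulus}
Let $\Omega\subset\mathbb S^3$ be a ball or a spherical shell. Let $\tau\subset\Omega$ be a union of disjoint proper arcs such that $\partial\Omega\cup\tau$ is connected and $\Omega\setminus\tau$ contains no incompressible torus. Then the following hold.
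\begin{enumerate}
\item[(i)] No ball in $\Omega$ meets $\tau$ in a single knotted arc.
\item[(ii)] Let $A\subset\Omega\setminus\tau$ be a proper annulus whose core is not null-homotopic in $\Omega\setminus\tau$. If $\partial A$ bounds an annulus $A'\subset\partial\Omega\setminus\tau$, then $A$ is parallel to $A'$ in $\Omega\setminus\tau$.
\end{enumerate}
\end{lemm}

\begin{proof}
The boundary of a non-trivial knot exterior in $\mathbb S^3$ can be compressed only on the outside, and only along the meridian. In~(i), the exterior of a knotted arc would therefore have incompressible boundary, since a meridian of $\tau$ is non-trivial in homology.

In~(ii), the torus $A\cup A'$ bounds a region $U\subset\Omega$ disjoint from~$\tau$. The core of $A$ bounds a disc in $\partial\Omega$ outside~$U$. If $U$ were a non-trivial knot exterior, this core would be its meridian. Compressing $\partial U$ in $\Omega\setminus\tau$ would then show that the core is null-homotopic. So $U$ is a solid torus, and the core of $A$ is its longitude.
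\end{proof}

\begin{lemm}\label{pieces}
For each $i$, the manifold $\Omega_i\setminus\Lambda$ contains no incompressible torus, and $\partial\Omega_i\setminus\Lambda$ is incompressible in it.
\end{lemm}

\begin{proof}
Let $1\leqslant i\leqslant d$. All four arcs of $\Lambda\cap\Omega_i$ join the two boundary spheres, which rules out a compressing disc. An annulus cuts $\Omega_i\setminus\Lambda$ into the complement of the tangle $W$ and the product of a twice-punctured disc with an interval. The core of this annulus is a basis element of the fundamental group of the product. So $\pi_1(\Omega_i\setminus\Lambda)$ is free, and there is no incompressible torus.

It remains to treat $\Omega_0$, the case of $\Omega_{d+1}$ being the same. The ball $\Omega_0$ contains an arc $x\subset Q$ and an unknotted arc $\alpha\subset O$. Close up $x$ by a short arc across the band of~$X$. The band then has a free end, which can be pulled back through the hook and around the annulus. The result is an unknot split from~$O$. In particular, $x$ is unknotted.

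A compressing disc for $\partial\Omega_0\setminus\Lambda$ would separate $x$ from $\alpha$, so the tangle $x\cup\alpha$ would be rational. The closure just described is a split link, which determines the slope of this tangle. It would follow that $x\cup\alpha$ is isotopic in $\Omega_0$, relative to the endpoints, to the union of the short arc and~$\alpha$.

The tangle $x\cup\alpha$ does not depend on $d$, so we may take $d=0$. By~\eqref{unwind} we may also take $Q$ to be the closure of $X\oplus Y$. Replacing $x$ by the short arc gives the band of $Y$ a free end, so $\Lambda$ would be the unlink, and $\mathscr K_{0,2}$ would be the unknot. This is impossible: $R_2(0)$ is rigid, whereas every diagram of the unknot with more than two vertical edges admits a destabilization after exchange moves~\cite{Dyn}. Hence no disc separates $x$ from~$\alpha$.

The exterior $V$ of $\alpha$ in $\Omega_0$ is a solid torus. It has a meridian disc $\Delta$ meeting $x$ in the two strands that join the band of $X$ to its hook. Cutting $(V,x)$ along $\Delta$ gives the tangle~$X$. Suppose $T\subset V\setminus x$ is an incompressible torus, chosen in its isotopy class to meet $\Delta$ in the fewest curves. No curve of $T\cap\Delta$ is trivial in $\Delta\setminus x$.

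If some curve encircles one puncture, surgery along an innermost such curve turns $T$ into a sphere meeting $x$ twice. As $x$ is unknotted, $T$ then bounds a solid torus disjoint from $x$, a contradiction. So all the curves are parallel to $\partial\Delta$ in $\Delta\setminus x$. They are not null-homotopic in $V\setminus x$, since otherwise $V$ would have a meridian disc missing $x$, and some disc would separate $x$ from~$\alpha$. Hence, if there are any curves, they cut $T$ into annuli.

No such annulus joins the two sides of $\Delta$. Indeed, on one side the curves encircle both ends of the hook and are null-homologous in the complement of the tangle~$X$. On the other side they encircle one end of each arc of the band and are not null-homologous. An annulus with both boundary curves on the same side can be removed by Lemma~\ref{annulus}(ii). So $T$ misses $\Delta$ and lies in the complement of the trivial tangle $X$, where it is compressible. This is a contradiction.
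\end{proof}

\begin{proof}[Proof of Proposition~\ref{hyp}]
Each $\Omega_i\setminus\Lambda$ is irreducible, since $\partial\Omega_i\cup(\Lambda\cap\Omega_i)$ is connected. By Lemma~\ref{pieces}, the complement of $\Lambda$ is then irreducible, and the punctured spheres $\Sigma_i\setminus\Lambda$ are incompressible in it.

Let $T$ be an incompressible torus in the complement of $\Lambda$, chosen in its isotopy class to meet the spheres in the fewest curves. By Lemma~\ref{pieces} there is at least one curve. All the curves are essential both in $T$ and in the punctured spheres, and they cut $T$ into annuli. Each curve either encircles one puncture or separates two punctures from the other two. The curves are parallel on $T$, so their linking numbers with $\Lambda$ modulo~$2$ agree. Hence they are all of the same kind.

Suppose they are of the second kind. In the first of the pieces $\Omega_i$ that $T$ meets, there is an annulus with both boundary curves on the same sphere. These two curves are parallel in the punctured sphere, so Lemma~\ref{annulus}(ii) contradicts minimality.

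So every curve encircles one puncture. By the same lemma, the two boundary curves of each annulus encircle different punctures. Each annulus therefore cuts off from its piece a ball containing a single arc of $\Lambda$. This arc is unknotted by Lemma~\ref{annulus}(i). Thus $T$ is made of tubes around arcs of $\Lambda$, and is boundary-parallel.

Finally, the linking number of $Q$ and $O$ is $\pm\sum_js_j=0$. A non-split two-component link with Seifert fibered exterior has non-zero linking number, by the classification in~\cite{BM}. So the exterior of $\Lambda$ is irreducible, atoroidal, and not Seifert fibered. By Thurston's hyperbolization theorem~\cite{Th}, the link $\Lambda$ is hyperbolic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} G.~Burde, K.~Murasugi. Links and Seifert fiber spaces. \emph{Duke Math. J.} \textbf{37} (1970), 89--93.

\bibitem{CGH} V.~Colin, E.~Giroux, K.~Honda. Finitude homotopique et isotopique des structures de contact tendues. \emph{Publ. Math. IH\'ES} \textbf{109} (2009), 245--293.

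\bibitem{Dyn} I.~Dynnikov. Arc-presentations of links: monotonic simplification. \emph{Fund. Math.} \textbf{190} (2006), 29--76.

\bibitem{TL} I.~Dynnikov. Transverse-Legendrian links. arXiv:1911.11806.

\bibitem{bypasses} I.~Dynnikov, M.~Prasolov. Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions. \emph{Trans. Moscow Math. Soc.} (2013), 97--144.

\bibitem{DP} I.~Dynnikov, M.~Prasolov. An algorithm for comparing Legendrian knots. \emph{Int. Math. Res. Not.} (2026), no.~20, rnag230. Statement numbers refer to arXiv:2309.05087.

\bibitem{DS} I.~Dynnikov, V.~Shastin. Distinguishing Legendrian knots with trivial orientation-preserving symmetry group. \emph{Algebr. Geom. Topol.} \textbf{23} (2023), 1849--1889.

\bibitem{EF} Ya.~Eliashberg, M.~Fraser. Topologically trivial Legendrian knots. \emph{J. Symplectic Geom.} \textbf{7} (2009), 77--127.

\bibitem{EFM} J.~Epstein, D.~Fuchs, M.~Meyer. Chekanov--Eliashberg invariants and transverse approximations of Legendrian knots. \emph{Pacific J. Math.} \textbf{201} (2001), 89--106.

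\bibitem{Et} J.~Etnyre. Neighborhoods of transverse knots and destabilizations. arXiv:2512.15651.

\bibitem{EH} J.~Etnyre, K.~Honda. Knots and contact geometry I: torus knots and the figure eight knot. \emph{J. Symplectic Geom.} \textbf{1} (2001), 63--120.

\bibitem{ELT} J.~Etnyre, D.~LaFountain, B.~Tosun. Legendrian and transverse cables of positive torus knots. \emph{Geom. Topol.} \textbf{16} (2012), 1639--1689.

\bibitem{ENV} J.~Etnyre, L.~Ng, V.~V\'ertesi. Legendrian and transverse twist knots. \emph{J. Eur. Math. Soc.} \textbf{15} (2013), 969--995.

\bibitem{HK} C.-S.~Hsueh, M.~Kegel. Monotone simplification of grid diagrams. arXiv:2612.09626.

\bibitem{Li} W.\,B.\,R.~Lickorish. Prime knots and tangles. \emph{Trans. Amer. Math. Soc.} \textbf{267} (1981), 321--332.

\bibitem{NT} L.~Ng, L.~Traynor. Legendrian solid-torus links. \emph{J. Symplectic Geom.} \textbf{2} (2004), 411--443.

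\bibitem{OST} P.~Ozsv\'ath, Z.~Szab\'o, D.~Thurston. Legendrian knots, transverse knots and combinatorial Floer homology. \emph{Geom. Topol.} \textbf{12} (2008), 941--980.

\bibitem{So} T.~Soma. Simple links and tangles. \emph{Tokyo J. Math.} \textbf{6} (1983), 65--73.

\bibitem{Th} W.~Thurston. Three dimensional manifolds, Kleinian groups and hyperbolic geometry. \emph{Bull. Amer. Math. Soc.} \textbf{6} (1982), 357--381.

\end{thebibliography}

\end{document}
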